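\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{problem}[subsubsection]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Fp{\overline{\mathbb{F}}_p}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fc{\mathfrak{c}}
\newcommand\Bun{\mathrm{Bun}}
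\newcommand\Hk{\mathrm{Hk}}
\newcommand\GL{\mathrm{GL}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\val{val}
\DeclareMathOperator\irr{irr}
\newcommand\psupp{\mathrm{supp}_p}
\newcommand\pr[1]{\langle #1\rangle}

\title{The $p$-curvature of Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a coherent Hecke eigen-$\cD$-module on the moduli of $G$-bundles with arbitrary level structure on a complex curve. We prove that, modulo a large prime, its $p$-support lies in the Hitchin fiber determined by the $p$-curvature of its eigenvalue. We deduce local-global compatibility for irregular classes in de Rham geometric Langlands: if the eigensheaf transforms by an additive character $\psi$ of a subgroup $K$ of the loop group, then the eigenvalue has the irregular class of an element of $d\psi+(\Lie K)^\perp$. For $\GL_n$, we also deduce that the eigensheaf of any irreducible connection reduces modulo $p$ to the eigensheaf of Bezrukavnikov and Braverman, whenever the latter is defined.
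\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: two compatibilities in geometric Langlands}

Fix a smooth connected projective curve $X$ over $\CC$, an effective divisor $D$ with complement $U$, and a connected reductive group $G$ with dual group $G^\vee$. Write $\Bun$ for the stack of $G$-bundles on $X$ trivialized along $D$.

Let $\sigma$ be a $G^\vee$-bundle with connection on $U$, with arbitrary singularities along $D$. By an \emph{eigensheaf with eigenvalue $\sigma$} we mean a complex $\cF$ of $\cD$-modules on $\Bun$, bounded and coherent on every smooth chart of finite type, such that
\begin{equation}\label{eq:eigen}
H_V(\cF)\simeq \cF\boxtimes V_\sigma \quad\text{on }\Bun\times U
\end{equation}
for every irreducible representation $V$ of $G^\vee$. Here $H_V$ is the Hecke functor. We ignore cohomological shifts, and we require no compatibility among the isomorphisms \eqref{eq:eigen}.

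Let $x_0$ be a point of $D$, with local coordinate $t$. Each side of \eqref{eq:eigen} has a local invariant at $x_0$. After adjoining a root $u=t^{1/N}$, the connection can be brought to the form
\begin{equation}\label{eq:turrittin}
d+(Q+B)\frac{dt}{t},\qquad Q\in u^{-1}\ft^\vee[u^{-1}],\quad B\in\fg^\vee[[u]];
\end{equation}
see \cite{BV}. The Weyl group orbit of $Q$ is the \emph{irregular class} $\irr_{x_0}(\sigma)$, and the order of its pole in $t$ is the \emph{slope}. The irregular class plays the role of the restriction of a Langlands parameter to wild inertia.

On the other side, $G(\CC[[t]])$ acts on $\Bun$ through a finite-dimensional quotient, by changing the trivialization at $x_0$. Let $\overline K$ be an algebraic subgroup of this quotient, $K\subset G(\CC[[t]])$ its preimage, and $\psi:\overline K\to\mathbb G_a$ a homomorphism. We say that $\cF$ has \emph{type} $(K,\psi)$ if its pullback under the action map $\Bun\times\overline K\to\Bun$ is isomorphic to $\cF\boxtimes(\cO,d+d\psi)$.

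\begin{problem}[Local-global compatibility]\label{prob:local}
Determine the irregular class of the eigenvalue from the type of the eigensheaf.
\end{problem}

A compatibility of this kind is expected in the local geometric Langlands program of Frenkel and Gaitsgory \cite{FG}. Explicit answers for particular types were predicted, in the $\ell$-adic setting, by Yun \cite{Yun} and Jakob--Yun \cite{JY}, following the work of Heinloth--Ng\^o--Yun \cite{HNY}.

Over $\CC$, the eigenvalue was identified for Kloosterman data on $\mathbb P^1$ by Zhu \cite{Zhu} and for epipelagic data by Chen--Yi \cite{CY}. Toral types were studied by Yi \cite{Yi}. For representations of the affine Kac--Moody algebra, depth and slope were compared by Chen--Kamgarpour \cite{CK} and Yang \cite{Yang}. These results rest on opers and the center at the critical level. We know of no earlier result that applies to an arbitrary eigensheaf of an arbitrary type.

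There is also a geometric Langlands correspondence for $\cD$-modules in characteristic $p$. It was built over an open subset of the Hitchin base by Bezrukavnikov--Braverman \cite{BB} for $\GL_n$, and by Chen--Zhu \cite{CZ} in general. It is a twisted Fourier--Mukai transform, and its construction is quite unlike that of the correspondence over $\CC$ \cite{FGV,Ga,GR1,GR5}.

\begin{problem}[Reduction modulo $p$]\label{prob:modp}
Do the eigensheaves over $\CC$ reduce to the eigensheaves in characteristic $p$?
\end{problem}

For $\GL_n$-opers, the two constructions were related by Bezrukavnikov and Travkin \cite{BT}, using the explicit presentation of the quantum Hitchin system. A general connection is not an oper.

We prove three theorems. The first locates the $p$-support of any eigensheaf. The second uses it to answer Problem~\ref{prob:local} for all groups, curves and types. The third answers Problem~\ref{prob:modp} for all irreducible $\GL_n$-connections on a projective curve of genus at least two.

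\subsection{The $p$-support of an eigensheaf}

Let $\cU\subset\Bun$ be a quasi-compact open substack. The curve, the connection and $\cF|_\cU$ are defined over a finitely generated subring $R\subset\CC$. A \emph{reduction} is a homomorphism $R\to k=\Fp$, for some prime $p$, and a subscript $k$ denotes base change along it. A statement holds for \emph{almost all reductions} if, after enlarging $R$, it holds for all of them.

Differential operators in characteristic $p$ have a large center, and the support of $\cF_k$ over this center is a closed subset
\[
\psupp(\cF_k)\subset T^*\cU_k .
\]
This is the $p$-support of \cite{Kon,Bi}. Unlike the singular support, it need not be conic.

Put $\fc=\fg^*/\!/G=\fg^\vee/\!/G^\vee$, and let $\fc_\omega$ be its twist by the canonical bundle. A point of $T^*\Bun$ is a Higgs field $\phi$, and its characteristic polynomial $h(\phi)$ is a section of $\fc_\omega$ over $U$. The characteristic polynomial of the $p$-curvature of $\sigma_k$ is the $p$-th power of a section $a(\sigma_k)$ of $\fc_\omega$ over $U_k$.

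The following is proved in Section~\ref{s:micro}.

\begin{theorem}\label{th:support}
Let $\cF$ be an eigensheaf with eigenvalue $\sigma$, and let $\cU\subset\Bun$ be a quasi-compact open substack. For almost all reductions,
\[
\psupp(\cF_k|_{\cU_k})\subset h^{-1}(a(\sigma_k)).
\]
\end{theorem}

\begin{remark}
The corresponding statement for singular support is Laumon's conjecture that eigensheaves are microsupported in $h^{-1}(0)$, proved in \cite{AGKRRV}. We use two geometric ideas from the study of singular support. One is the computation of covectors on a resolved Hecke correspondence, due to Nadler and Yun \cite[\S5.2]{NY}, who treat nilpotent Higgs fields. The other, from \cite{AGKRRV}, is to look for a Hecke modification that is isolated in an affine Springer fiber. They bound the $p$-support of $H_V(\cF)$ from above and from below. We need both bounds, and a convexity argument, to single out one nonzero Hitchin fiber.
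\end{remark}

\subsection{The irregular class of the eigenvalue}

Attach to a type $(K,\psi)$ the affine space
\[
\Omega(K,\psi)=\Big\{\gamma\in\fg^*((t))\ \Big|\ \Res\pr{\gamma,\xi}\frac{dt}{t}=d\psi(\xi)\text{ for all }\xi\in\Lie K\Big\}.
\]
The semisimple part of any $\gamma\in\fg^*((t))$ is conjugate to a Puiseux series with coefficients in $\ft^*=\ft^\vee$. Let $\irr(\gamma)$ be the Weyl group orbit of the polar part of this series.

\begin{theorem}[Local-global compatibility]\label{th:local}
Let $\cF$ be a nonzero eigensheaf with eigenvalue $\sigma$, of type $(K,\psi)$ at $x_0$. Then
\[
\irr_{x_0}(\sigma)=\irr(\gamma)\quad\text{for some }\gamma\in\Omega(K,\psi).
\]
\end{theorem}

For the types used in representation theory, this gives a formula. Let $y$ be a rational point of the closed fundamental alcove, with Moy--Prasad subgroups $G_{y,r}\supset G_{y,r+}$. For $r>0$, a linear form $\psi$ on $G_{y,r}/G_{y,r+}$ is represented by a homogeneous element of $\fg^*((t))$. Conjugation by $t^y$ takes this element to $t^{-r}\gamma_\psi$ with $\gamma_\psi\in\fg^*$. Let $s_\psi\in\ft^*$ be conjugate to the semisimple part of $\gamma_\psi$.

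Next, let $Q\in u^{-1}\ft^*[u^{-1}]$. For a root $\alpha$, let $r_\alpha\geq0$ be the order of the pole in $t$ of $\pr{\alpha^\vee,Q}$. Enlarging $N$ if necessary, and identifying $\fg^*$ with $\fg$, set
\[
L_Q=\ft[[u]]\oplus\bigoplus_\alpha t^{-r_\alpha/2}\fg_\alpha[[u]].
\]

\begin{cor}\label{cor:types}
Let $\cF$ be a nonzero eigensheaf with eigenvalue $\sigma$.
\begin{enumerate}
\item If $\cF$ has type $(G_{y,r+},0)$ with $r\geq0$, then $\sigma$ has slope at most $r$ at $x_0$.
\item If $\cF$ has type $(G_{y,r},\psi)$ with $\psi$ as above, then $\irr_{x_0}(\sigma)$ is $t^{-r}s_\psi$ plus less singular terms. In particular, the slope equals $r$ if and only if $\gamma_\psi$ is not nilpotent.
\item If $\cF$ has type $(K,\psi)$, and $\Omega(K,\psi)$ is conjugate under $G(\CC((u)))$ into $Q+L_Q$, then $\irr_{x_0}(\sigma)$ is the orbit of $Q$.
\end{enumerate}
\end{cor}

The theorem and its corollary are proved in Section~\ref{s:local-global}.

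\begin{remark}
The lattice $L_Q$ is the annihilator of the lattice defined by $\val>0$ on $\ft$ and $\val>r_\alpha/2$ on $\fg_\alpha$. This is the shape of the groups $K_+$ in Yu's construction of supercuspidal representations \cite{Yu}. Thus (3) computes the entire irregular class for the loop group versions of Yu's types.

It also applies to epipelagic and euphotic data. There $r=1/m$, the grading defined by $y$ takes values in $\frac1m\ZZ$, and $\gamma_\psi$ is semisimple. So $\Omega$ is conjugate into $t^{-1/m}s_\psi+\fg^*[[t^{1/m}]]$, and the irregular class is exactly that of $t^{-1/m}s_\psi$.
\end{remark}

\begin{remark}
Theorem~\ref{th:local} concerns the wild part of $\sigma$ at $x_0$. We do not determine the formal monodromy, and we do not address the existence of eigensheaves or the $\ell$-adic form of the problem.
\end{remark}

\subsection{Reduction of eigensheaves modulo $p$}

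Now take $G=\GL_n$, $D=0$, and $X$ of genus $g\geq2$. Let $\sigma$ be an irreducible connection of rank $n$ and $\cF_\sigma$ its eigensheaf. When the spectral curve of $a(\sigma_k)$ is smooth, Bezrukavnikov and Braverman construct an eigensheaf $\mathcal B_{\sigma_k}$ on $\Bun_k$ with eigenvalue $\sigma_k$. Section~\ref{s:BB} establishes the following.

\begin{theorem}[Reduction modulo $p$]\label{th:BB}
Let $\cU\subset\Bun$ be a quasi-compact open substack. For almost all reductions, if the spectral curve of $a(\sigma_k)$ is smooth, then
\[
(\cF_\sigma|_\cU)_k\simeq\mathcal B_{\sigma_k}|_{\cU_k}.
\]
\end{theorem}

\begin{remark}
Theorems~\ref{th:support} and~\ref{th:local} do not depend on the geometric Langlands equivalence. Theorem~\ref{th:BB} uses it through the formula of Gaitsgory and Raskin for the characteristic cycle of $\cF_\sigma$.
\end{remark}

\section{Notation}

\subsection{Groups}

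Let $T\subset G$ be a maximal torus, $\Lambda$ its cocharacter lattice, and $W$ the Weyl group. We use the split forms of $G$ and $G^\vee$ over $\ZZ$. For $\lambda,\mu\in\Lambda$, write $\mu\preceq\lambda$ if $\mu$ lies in the convex hull of $W\lambda$. Let $V_\lambda$ be the irreducible complex representation of $G^\vee$ with extreme weight $\lambda$. Its weights are $\preceq\lambda$.

The letter $k$ stands for $\CC$ or for an algebraically closed field whose characteristic $p$ is large in terms of $G$. In particular $p>|W|$, there is a nondegenerate invariant form identifying $\fg^*$ with $\fg$, and Chevalley restriction holds for $G$, $G^\vee$ and their Levi subgroups. We have
\[
\ft^*=\ft^\vee=\Hom(\Lambda,k),\qquad \fc=\ft^*/W .
\]
A \emph{diagonal form} of an element of $\fg^*$, $\fg^\vee$ or $\fc$ is an element of $\ft^*$ with the same image in $\fc$. It is unique up to $W$. We call $\lambda\in\Lambda$ \emph{adapted} to $s\in\ft^*$ if $\pr{\alpha,\lambda}=0$ in $\ZZ$ for every root $\alpha$ with $\pr{\alpha^\vee,s}=0$.

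\subsection{Connections}

The $p$-curvature of a connection in characteristic $p$ is $\Psi(v)=\nabla_v^p-\nabla_{v^{[p]}}$. For a $G^\vee$-connection $\sigma_k$ on $U_k$, it is a horizontal section of $\fg^\vee_{\sigma_k}\otimes\omega^p$. Hence, for each homogeneous invariant polynomial $f$ with integer coefficients, $f(\Psi)$ is a $p$-th power. The section $a(\sigma_k)$ of $\fc_\omega$ is defined by
\begin{equation}\label{eq:a}
f(a(\sigma_k))^p=f(\Psi);
\end{equation}
see \cite{LP,CZ}. Suppose that $t$ is a coordinate at $x\in U_k$, and that $s'$ is a diagonal form of $a(\sigma_k)(x)$, with $\omega$ trivialized by $dt$. Then the eigenvalues of $\Psi(\partial_t)$ at $x$ on a representation $V$ are the numbers $\pr{\mu,s'}^p$, where $\mu$ runs over the weights of $V$.

\section{Local constructions}

Let $\overline\cK$ be an algebraic closure of $k((t))$, with $\val(t)=1$, and let $\overline\cO$ be its valuation ring. As above $u=t^{1/N}$, where $N$ is invertible in $k$. We write $x_\alpha$ for the root subgroups and $e_\alpha$ for the corresponding root vectors.

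\subsection{Perturbations of a polar element}

The next lemma is a version of a descent argument familiar from the theory of supercuspidal representations; compare \cite{Yu}.

\begin{lemma}\label{l:lattice}
Let $k=\CC$ and $Q\in u^{-1}\ft^*[u^{-1}]$. Every element of $Q+L_Q$ has a diagonal form $Q+b$ with $b\in\Hom(\Lambda,\overline\cO)$.
\end{lemma}

\begin{proof}
Identify $\fg^*$ with $\fg$, and put $\fg_0=\ft$ and $r_0=0$. Call a root $\alpha$ active if $r_\alpha>0$. Let $B\in L_Q$, and suppose that its coefficients satisfy $\val B_\alpha\geq\epsilon-r_\alpha/2$ for all active $\alpha$. This holds initially with $\epsilon=0$.

For an active $\alpha$, conjugate $Q+B$ by $x_\alpha(c)$ with $c=B_\alpha/\alpha(Q)$. Then $\val c\geq\epsilon+r_\alpha/2$. The conjugation sends $Q$ to $Q-B_\alpha e_\alpha$. It also adds to $B$ constant multiples of $c^iB_\beta$, for $i\geq1$, in the weight spaces $\beta'=\beta+i\alpha$. Since $r_\beta\leq\max(r_\alpha,r_{\beta'})$, such a term has valuation at least
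\[
\epsilon+\frac{r_\alpha-r_\beta}{2}\ \geq\ \epsilon-\frac{r_{\beta'}}{2}+\frac{\min(r_\alpha,r_{\beta'})}{2}.
\]
So we remain in $Q+L_Q$, and after treating each active root once we may replace $\epsilon$ by $\epsilon+1/N$.

The product of the conjugating elements converges. In the limit, $B$ is an integral element of the centralizer of $Q$, and the assertion follows.
\end{proof}

\subsection{The $p$-curvature of a formal connection}

That $p$-curvature detects irregularity goes back to Katz \cite{Ka}. We need the following precise form.

\begin{lemma}\label{l:pcurv}
Let $k$ have characteristic $p$, and consider a connection \eqref{eq:turrittin} over $k((u))$ in which $Q$ has degree less than $p$ in $u^{-1}$. Then $\Psi(t\partial_t)$ has a diagonal form $\mu\mapsto\pr{\mu,Q+b}^p$, with $b\in\Hom(\Lambda,\overline\cO)$.
\end{lemma}

\begin{proof}
Let $\fm\subset\fg^\vee$ be the common centralizer of the coefficients of $Q$. If $\alpha$ is a root of $G^\vee$ outside $\fm$, then $\alpha(Q)$ has a pole. Suppose that $u^j$ divides $B_\alpha$ for all such $\alpha$. A gauge transformation by $x_\alpha(B_\alpha/\alpha(Q))$ removes the term $B_\alpha e_\alpha$, and otherwise changes $B$ by an element of $u^{j+1}\fg^\vee[[u]]$. Iterating, we may assume that $B\in\fm[[u]]$.

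Put $\delta=t\partial_t$, so that $\delta^{[p]}=\delta$. The elements $\delta^i(Q)$ commute with each other and with $B$. In any representation, Jacobson's formula therefore gives
\[
(\delta+B+Q)^p=(\delta+B)^p+Q^p+\delta^{p-1}(Q).
\]
The bound on the degree of $Q$ gives $\delta^{p-1}(Q)=Q$. Hence $\Psi(\delta)=Q^{[p]}+\Psi_B$, where $\Psi_B=(\delta+B)^p-(\delta+B)$ lies in $\fm[[u]]$. The first term is central in $\fm$, and the second has an integral diagonal form. Taking $p$-th roots in $\overline\cO$ finishes the proof.
\end{proof}

\subsection{A criterion for conjugacy}

For $s,s'\in\Hom(\Lambda,k)$ and $\lambda\in\Lambda$, consider two conditions.
\begin{itemize}
\item[$(A_\lambda)$] There is $\mu\preceq\lambda$ with $\pr{\lambda,s'}=\pr{\mu,s}$.
\item[$(B_\lambda)$] If $\lambda$ is adapted to $s$, there is $\mu\preceq\lambda$ with $\pr{\lambda,s}=\pr{\mu,s'}$.
\end{itemize}

\begin{lemma}\label{l:conj}
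There are a finite set $\Lambda_0\subset\Lambda$ and an integer $p_0$ with the following property. If $k$ has characteristic greater than $p_0$, and $(A_\lambda)$ and $(B_\lambda)$ hold for all $\lambda\in\Lambda_0$, then $s'\in Ws$.
\end{lemma}

\begin{proof}
Suppose not. Choose counterexamples for an exhaustion of $\Lambda$ by finite sets, in characteristics tending to infinity. Each of $(A_\lambda)$, $(B_\lambda)$ and $s'\notin Ws$ is a finite Boolean combination of linear equations. An ultraproduct thus gives a field $k'$ of characteristic zero and $s,s'\in\Hom(\Lambda,k')$ satisfying both conditions for every $\lambda$, with $s'\notin Ws$.

Identify $\Lambda_\QQ$ with its dual by a positive definite $W$-invariant form. Let $\ell:k'\to\QQ$ be $\QQ$-linear, and put $v=\ell\circ s$ and $v'=\ell\circ s'$. The conditions $(A_\lambda)$ give
\[
(\lambda,v')\leq\max_{w\in W}(\lambda,wv)\quad\text{for all }\lambda .
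\]
Hence $v'$ lies in the convex hull of $Wv$.

We claim that $|v'|\geq|v|$. We may assume $v\neq0$. Let $\lambda\in\Lambda$ be a positive multiple of $v$. Any reflection that fixes $s$ also fixes $v$, so $\lambda$ is adapted to $s$. Then $(B_\lambda)$ gives
\[
|\lambda|\,|v|=(\lambda,v)=(\mu,v')\leq|\lambda|\,|v'|,
\]
which proves the claim. By strict convexity of the ball, $v'\in Wv$.

The rational vector space of all $\ell$ is therefore the union of the finitely many subspaces $\{\ell\mid\ell\circ(s'-ws)=0\}$. One of them must be the whole space. So $s'\in Ws$, a contradiction.
\end{proof}

\section{Constructions over a curve}

Throughout this section we work over $k$. The tangent space of a smooth stack at a point is the space of isomorphism classes of first-order deformations, and a covector is an element of its dual.

\subsection{Higgs fields}

Let $E$ be a point of $\Bun$, and let $e$ be a frame of $E$ on the formal disk at $x\in X$, extending the given trivialization if $x\in D$. For $\eta\in G(k((t)))$, let $E^\eta$ be the bundle that equals $E$ away from $x$ and has $e\eta$ as a frame on the disk.

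We identify $T^*_E\Bun$ with $H^0(X,\fg^*_E\otimes\omega(D))$ by Serre duality, with the sign fixed by
\begin{equation}\label{eq:residue}
\Big\langle\phi,\frac{d}{d\epsilon}E^{1+\epsilon\xi}\Big\rangle=\Res_x\pr{\phi,\xi},\qquad\xi\in\fg((t)).
\end{equation}
For $x\in U$, we write $\phi(x)$ for the value of $\phi/dt$ at $x$ in the frame $e$.

\subsection{Hecke modifications}

Let $\Hk$ classify a point $x\in U$, two points $E,E'$ of $\Bun$, and an isomorphism between them away from $x$. It has projections
\[
\Bun\xleftarrow{\ \pi\ }\Hk\xrightarrow{\ q\ }\Bun\times U,\qquad \pi=E,\quad q=(E',x).
\]
For $\mu\in\Lambda$, let $\Hk^\mu$ be the locus where $E$ and $E'$ have frames at $x$ related by $e=e't^{-\mu}$. It depends only on $W\mu$. It is smooth over $\Bun\times U$, with fiber an orbit of $G(k[[t]])$ in the affine Grassmannian. The closure of $\Hk^\lambda$ is a union of strata $\Hk^\mu$ with $\mu\preceq\lambda$.

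Over $\CC$, the functor $H_{V_\lambda}$ pulls back along $\pi$, tensors with the intersection complex of this closure, and pushes forward along $q$. Thus for $G=\mathbb G_m$, the functor $H_{V_1}$ is pullback along $(E',x)\mapsto E'(x)$.

The following computation extends the one in \cite[\S5.2]{NY} to arbitrary Higgs fields.

\begin{lemma}\label{l:covector}
Let $z=(x,E,E')\in\Hk^\mu$, with frames $e=e't^{-\mu}$. Let $\phi$ and $\phi'$ be Higgs fields on $E$ and $E'$, and let $\theta\in k$. The equality
\begin{equation}\label{eq:covector}
\pi^*\phi=q^*(\phi',\theta\,dt)\quad\text{on }T_z\Hk^\mu
\end{equation}
holds if and only if $\phi=\phi'$ away from $x$ and $\theta=\pr{\mu,\phi(x)}$. In that case $h(\phi)=h(\phi')$, and $\theta=\pr{\mu,s}$ for some diagonal form $s$ of $\phi(x)$.
\end{lemma}

\begin{proof}
We test \eqref{eq:covector} on three kinds of tangent vectors.

(a) Reglue both bundles by $1+\epsilon\xi$ at a point $x_1\neq x$ of $U$. These vectors surject onto $T_{E'}\Bun$, because $X\setminus x_1$ is affine. By \eqref{eq:residue}, equality on all of them means that $\phi=\phi'$ near $x_1$, and hence on $X\setminus x$.

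(b) Keep $x$ and $E'$ fixed, and replace $e$ by $e'(1+\epsilon\xi)t^{-\mu}$ with $\xi\in\fg[[t]]$. These vectors span the tangent space to the fiber of $q$. The right side of \eqref{eq:covector} vanishes on them. The left side gives $\Res_x\pr{\phi,\xi}$, computed in the frame $e'$. This vanishes if $\phi=\phi'$ away from $x$, since $\phi'$ is regular in that frame.

(c) Keep $E'$ fixed, move $x$ to $t=\epsilon$, and replace $e$ by
\[
e'(t-\epsilon)^{-\mu}=e(1+\epsilon\mu/t).
\]
The two sides of \eqref{eq:covector} take the values $\pr{\mu,\phi(x)}$ and $\theta$.

Together these vectors span $T_z\Hk^\mu$, which proves the equivalence. The equality $h(\phi)=h(\phi')$ follows.

Since $\phi$ is regular in both frames, $\phi(x)$ has no component along the roots $\alpha$ with $\pr{\alpha,\mu}>0$. So the limit $\phi_0=\lim_{c\to\infty}\Ad_{\mu(c)}\phi(x)$ exists. It lies in the Lie algebra of the centralizer $L$ of $\mu$. Choose $s\in\ft^*$ in the closure of the $L$-orbit of $\phi_0$. Both the map to $\fc$ and the function $\pr{\mu,-}$ are $L$-invariant, so they take the same values at $\phi(x)$ and at $s$.
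\end{proof}

\subsection{An isolated modification}

The next lemma adapts the construction used in \cite{AGKRRV} to prove Laumon's conjecture.

\begin{lemma}\label{l:isolated}
Let $\phi$ be a Higgs field on $E$, let $x\in U$, and let $s$ be a diagonal form of $\phi(x)$. Suppose that $\lambda$ is adapted to $s$. Then there are $z=(x,E,E')\in\Hk^\lambda$ and a Higgs field $\phi'$ on $E'$ such that:
\begin{enumerate}
\item $\pi^*\phi=q^*(\phi',\pr{\lambda,s}dt)$ on $T_z\Hk^\lambda$;
\item $z$ is isolated among the points $z_1\in\Hk^\lambda\cap q^{-1}(E',x)$ for which $\phi'$ extends to a Higgs field on $\pi(z_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the connected centralizer of $s$. Write $\fg=\fl\oplus\fl^\perp$, where $\fl^\perp$ is the sum of the root spaces outside $\fl$. By assumption $\lambda$ is central in $L$.

Choose the frame $e$ so that $\phi(x)=s+\nu$ with $\nu\in\fl$ nilpotent. Then $\ad\phi(x)$ is invertible on $\fl^\perp$. Changing $e$ order by order in $t$, we can arrange that $\phi/dt\in\fl[[t]]$.

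Let $E'$ be the modification with frame $e'=et^\lambda$. The matrix of $\phi$ is the same in both frames, so $\phi$ defines a Higgs field $\phi'$ on $E'$. The function $\pr{\lambda,-}$ is $L$-invariant, so it vanishes on $\nu$. Now (1) follows from Lemma~\ref{l:covector}.

The fiber $\Hk^\lambda\cap q^{-1}(E',x)$ is the $G(k[[t]])$-orbit of $t^{-\lambda}$ in the affine Grassmannian. The points $z_1$ in (2) are the zeros of the vector field on this orbit defined by $\phi'/dt\in\fg[[t]]$. Up to sign, the linearization of the vector field at $z$ is the action of $\ad(\phi'/dt)$ on
\[
\fg[[t]]\big/\big(\fg[[t]]\cap\Ad_{t^{-\lambda}}\fg[[t]]\big).
\]
This finite-dimensional space is a quotient of $\fl^\perp[[t]]$, on which $\ad(\phi'/dt)$ is invertible. So the zero at $z$ is nondegenerate, hence isolated.
\end{proof}

\section{Microlocal geometry modulo $p$}\label{s:micro}

\subsection{The $p$-support}

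\subsubsection{Varieties}
Let $Y$ be a smooth variety over $k=\Fp$, and $\cD_Y$ its sheaf of crystalline differential operators. It is an Azumaya algebra of rank $p^{2\dim Y}$ over the Frobenius twist $(T^*Y)^{(1)}$; see \cite{BMR}. We identify the $k$-points of $T^*Y$ and of its twist. Explicitly, $(y,\xi)$ corresponds to the central character
\[
f^p\mapsto f(y)^p,\qquad v^p-v^{[p]}\mapsto\pr{\xi,v}^p .
\]
For a bounded coherent complex $M$, let $\psupp(M)\subset T^*Y$ be the union of the supports of its cohomology sheaves over the center.

The $p$-support of an external product is the product of the $p$-supports. That of a vector bundle with connection consists of the $p$-th roots of the joint eigenvalues of its $p$-curvature. In particular, the $p$-support of $(\cO,d+d\psi)$ is the graph of $d\psi$.

A morphism $q:Z\to Y$ of smooth varieties gives maps
\[
T^*Z\xleftarrow{\ dq\ }Z\times_YT^*Y\xrightarrow{\ q_\natural\ }T^*Y .
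\]
We use the same names for their Frobenius twists. By \cite[\S3]{BB}, the transfer bimodule is a Morita equivalence between $dq^*\cD_Z$ and $q_\natural^*\cD_Y$. Suppressing this equivalence, the inverse and direct images of $\cD$-modules are
\begin{equation}\label{eq:functors}
q^*=R(dq)_*\circ Lq_\natural^*,\qquad q_+=Rq_{\natural*}\circ L(dq)^* .
\end{equation}
For smooth $q$, it follows that
\begin{equation}\label{eq:pullback}
\psupp(q^*M)=dq\big(q_\natural^{-1}\psupp(M)\big).
\end{equation}

\begin{lemma}\label{l:push}
Let $q$ be proper, let $M$ be a bounded coherent complex on $Z$, and put $\Gamma=(dq)^{-1}\psupp(M)$. Let $\eta\in T^*Y$.
\begin{enumerate}
\item If $\eta\in\psupp(q_+M)$, then $\Gamma\cap q_\natural^{-1}(\eta)$ is nonempty.
\item If $\Gamma\cap q_\natural^{-1}(\eta)$ has an isolated point, then $\eta\in\psupp(q_+M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $L(dq)^*M$ is bounded and coherent. By Nakayama's lemma, its support is exactly $\Gamma$. With \eqref{eq:functors}, this gives (1).

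For (2), pass to the completed local ring at $\eta$. Since $q_\natural$ is proper, the isolated point lies in an open and closed part of $\Gamma$ that is finite over this ring. The corresponding direct summand of $L(dq)^*M$ is nonzero, and so is its direct image.
\end{proof}

\subsubsection{Models}
We use the standard procedure of spreading out; compare \cite{Bi}. Finitely many smooth complex varieties, morphisms, bounded coherent complexes of $\cD$-modules, and isomorphisms between such complexes are defined over a finitely generated ring $R\subset\CC$. We take $R$ smooth over $\ZZ$.

Smooth pullback, external product, proper direct image and $R\mathcal Hom(-,\cD)$ are defined over $R$. They preserve bounded coherent complexes and commute with derived base change.

By generic freeness, applied to good filtrations, we may also assume that the cohomology sheaves of our finitely many complexes are free over $R$ on a fixed affine cover. Then taking cohomology commutes with reduction, and nonzero complexes have nonzero reductions.

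\subsubsection{Stacks}
A \emph{chart} is a smooth morphism $S\to\Bun$ from a variety. We write $\cF_S$ for the pullback of $\cF$. Higgs fields on the image of $y\in S$ form a subspace of $T^*_yS$.

Given finitely many charts, we include in our model the isomorphisms between the two pullbacks of $\cF$ to each fiber product $S_1\times_\Bun S_2$. By \eqref{eq:pullback}, a covector $\xi_1$ in $\psupp(\cF_{S_1,k})$ then has, at any point of the fiber product above it, the same pullback as some covector $\xi_2$ in $\psupp(\cF_{S_2,k})$.

The tangent space of the fiber product surjects onto the fiber product of the tangent spaces over $T_E\Bun$. So $\xi_1$ and $\xi_2$ come from one and the same Higgs field. Thus all the $p$-supports are pulled back from a single set of Higgs bundles. This set is $\psupp(\cF_k)$, defined over the union of the images of the charts.

\subsection{Analysis of Hecke functors}

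\begin{proof}[Proof of Theorem~\ref{th:support}]
An equality of sections of $\fc_\omega$ can be checked on a dense open subset of the curve. So we may restrict the Hecke functors to a smaller $U$, and assume that there is an \'etale map $U\to\mathbb A^1$. It provides a coordinate $t$ at each point of $U$.

\smallskip\noindent\emph{Step 1: the model.}
Let $\Lambda_0$ and $p_0$ be as in Lemma~\ref{l:conj}. Choose a chart $S$ whose image contains $\cU$, and also contains every $E'$ such that $(x,E,E')\in\Hk^\lambda$ for some $E\in\cU$ and $\lambda\in\Lambda_0$.

Fix $\lambda\in\Lambda_0$. Under the projection to $(E,x)$, the closure of $\Hk^\lambda$ is a bundle with fiber a Schubert variety. As in \cite{NY}, choose a projective resolution of this variety that is equivariant for $G(\CC[[t]])$ and is an isomorphism over the open orbit \cite[Prop.~3.9.1]{Ko}. Form the associated bundle, and pull it back along the chart $S$ in the variable $E'$. The result is a smooth variety $Z$ with maps
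\[
\Bun\xleftarrow{\ \pi\ }Z\xrightarrow{\ q\ }S\times U,
\]
where $\pi$ is smooth and $q$ is proper.

By the equivariant decomposition theorem \cite{BL}, the direct image of the constant sheaf of the resolution is a sum of shifted intersection complexes of orbits, and the open orbit occurs. Therefore \eqref{eq:eigen} gives
\begin{equation}\label{eq:resolved}
q_+\cF_Z\simeq\bigoplus_i\cF_S\boxtimes(V_{\mu_i})_\sigma[n_i],
\end{equation}
where all $\mu_i\preceq\lambda$, and one of the $\mu_i$ equals $\lambda$.

Spread out these data, together with the group actions and the stratifications, for the finitely many $\lambda\in\Lambda_0$. Invert $p_0!$ in $R$, and fix any reduction.

Let $(E,\phi)\in\psupp(\cF_k)$ with $E\in\cU_k$, and let $x\in U_k$. Choose diagonal forms $s$ of $\phi(x)$ and $s'$ of $a(\sigma_k)(x)$. By Lemma~\ref{l:conj}, it suffices to verify $(A_\lambda)$ and $(B_\lambda)$ for $\lambda\in\Lambda_0$.

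\smallskip\noindent\emph{Step 2: condition $(A_\lambda)$.}
Lift $E$ to $S_k$. The covector $\eta=(\phi,\pr{\lambda,s'}dt)$ at $(E,x)$ lies in the $p$-support of the right side of \eqref{eq:resolved}. By Lemma~\ref{l:push}(1), there are a point $\tilde z\in Z_k$ over $(E,x)$ and a Higgs field $\phi_1$ on $\pi(\tilde z)$ with $\pi^*\phi_1=q^*\eta$ on $T_{\tilde z}Z_k$.

The image $z$ of $\tilde z$ lies in a stratum $\Hk^\mu$ with $\mu\preceq\lambda$. Every tangent vector to this stratum at $z$ lifts to $T_{\tilde z}Z_k$. Indeed, the map from the resolved stack is smooth-locally the product of the resolution with a fixed base. Moreover, the tangent space to an orbit is spanned by the vector fields of $\fg[[t]]$, and these lift to the resolution.

Hence $\pi^*\phi_1=q^*\eta$ on $T_z\Hk^\mu$. By Lemma~\ref{l:covector}, we have $h(\phi_1)=h(\phi)$ and $\pr{\lambda,s'}=\pr{\mu,ws}$ for some $w\in W$. This is $(A_\lambda)$.

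\smallskip\noindent\emph{Step 3: condition $(B_\lambda)$.}
Suppose that $\lambda$ is adapted to $s$. Take $z=(x,E,E')$ and $\phi'$ from Lemma~\ref{l:isolated}, and lift $E'$ to $S_k$. Since $z$ lies in the open stratum, it then determines a point of $Z_k$. Put $\eta=(\phi',\pr{\lambda,s}dt)$, and define $\Gamma$ as in Lemma~\ref{l:push} for $M=\cF_{Z,k}$.

By Lemma~\ref{l:isolated}(1), the pair $(z,\eta)$ lies in $\Gamma$. If $(z_1,\eta)\in\Gamma$ and $z_1$ is in the open stratum, then $\phi'$ extends to $\pi(z_1)$, by Lemma~\ref{l:covector}. So Lemma~\ref{l:isolated}(2) shows that $(z,\eta)$ is isolated in $\Gamma\cap q_\natural^{-1}(\eta)$.

By Lemma~\ref{l:push}(2), the covector $\eta$ lies in the $p$-support of \eqref{eq:resolved}. Consequently $\pr{\lambda,s}=\pr{\mu,s'}$ for a weight $\mu$ of some $V_{\mu_i}$. Since $\mu\preceq\lambda$, this is $(B_\lambda)$.
\end{proof}

\section{Local-global compatibility}\label{s:local-global}

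\subsection{Arbitrary types}

\begin{proof}[Proof of Theorem~\ref{th:local}]
The statement does not depend on the coordinate, since it concerns the forms $Q\,dt/t$ and $\gamma\,dt/t$. So we take $t$ to be a rational function on $X$. We also take $N$ divisible by $|W|!$.

Trivialize $\sigma$ at the generic point of $X$, and choose a gauge transformation in $G^\vee(\CC((u)))$ that brings it to the form \eqref{eq:turrittin}. Any sufficiently close gauge transformation does the same, with the same $Q$. Since $G^\vee(\CC(u))$ is dense, we may choose it rational in $u$. Then the gauge transformation and the form \eqref{eq:turrittin} are defined over $R((u))$ for a finitely generated ring $R$.

Choose a chart $S$ with $\cF_S\neq0$. The action map $S\times\overline K\to\Bun$ is also a chart. Enlarge $R$ so that the isomorphism expressing the type of $\cF$ on this chart is defined over $R$. Enlarge it further so that, for every reduction, $\cF_{S,k}$ is nonzero, Theorem~\ref{th:support} holds on the image of $S$, and the hypotheses of Lemma~\ref{l:pcurv} hold.

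Fix a reduction, and pick $(E,\phi)$ in the nonempty set $\psupp(\cF_{S,k})$. By \eqref{eq:pullback}, the pullback of $\phi$ under the action map lies in the $p$-support of $\cF_{S,k}\boxtimes(\cO,d+d\psi)$. Its component along $\overline K$ at the identity is therefore $d\psi$. Expand $\phi=\gamma\,dt/t$ at $x_0$, in a frame extending the level structure. By \eqref{eq:residue}, we have just shown that $\gamma\in\Omega(K,\psi)_k$.

By Theorem~\ref{th:support}, $h(\phi)=a(\sigma_k)$. By \eqref{eq:a} and Lemma~\ref{l:pcurv}, $\gamma$ therefore has a diagonal form $Q+b$ with $b$ integral. A diagonal form of $\gamma$ is defined over an extension of $k((t))$ of degree at most $|W|$. Such an extension is tame and lies in $k((u))$. Hence $b\in\ft^*[[u]]$.

It remains to return to $\CC$. Consider the conditions
\begin{equation}\label{eq:system}
\gamma\in\Omega(K,\psi),\qquad b\in\ft^*[[u]],\qquad f(\gamma)=f(Q+b),
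\end{equation}
where $f$ runs over generators of the invariant polynomials. The elements of $\Omega(K,\psi)$ have poles of bounded order. So \eqref{eq:system} is a countable system of polynomial equations over $R$ in the coefficients of $\gamma$ and $b$. Let $P$ be the $R$-algebra that it presents.

We have shown that every reduction $R\to k$ extends to $P$. Each nonzero element of $R$ survives in some reduction, so $R\to P$ is injective, and $P\otimes_R\CC\neq0$. A nonzero countably generated $\CC$-algebra has a $\CC$-point, because $\CC$ is uncountable. Such a point is an element $\gamma\in\Omega(K,\psi)$ for which $\irr(\gamma)$ is the orbit of $Q$.
\end{proof}

\subsection{Moy--Prasad and Yu types}

\begin{proof}[Proof of Corollary~\ref{cor:types}]
Choose $N$ so that $Ny\in\Lambda$. Conjugation by $t^y$ takes the Moy--Prasad filtration of $\fg^*((t))$ to the filtration by valuation on $\fg^*((u))$.

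In case (1), it takes $\Omega$ to a set of elements of valuation at least $-r$. Their diagonal forms also have valuation at least $-r$.

In case (2), it takes $\Omega$ to a set of elements $t^{-r}(\gamma_\psi+\gamma')$ with $\val\gamma'>0$. Since $\ft^*\to\fc$ is finite, $\gamma_\psi+\gamma'$ has an integral diagonal form with constant term $s_\psi$.

In case (3), every element of $\Omega$ has irregular class $WQ$, by Lemma~\ref{l:lattice}.

In each case Theorem~\ref{th:local} gives the conclusion.
\end{proof}

\section{Comparison with the correspondence in characteristic $p$}\label{s:BB}

In this section $G=\GL_n$, $D=0$ and $g\geq2$. Let $\Bun^d$ be the component of degree $d$. We write $H$ for the Hecke functor of the standard representation. Its correspondence classifies inclusions $E'\subset E$ with quotient of length one, and $q$ is a projective bundle.

\subsection{Split modules}

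Let $k=\Fp$, and let $\sigma_k$ be a connection of rank $n$ whose $p$-support $C\subset T^*X_k$, the spectral curve of $a(\sigma_k)$, is smooth as a scheme. The Hitchin fiber $J=h^{-1}(a(\sigma_k))$ is the Picard stack of the connected curve $C$; see \cite{BNR}. Its part $J^d$ over $\Bun^d$ is smooth and irreducible. For a chart $S$, the fiber product $J_S=J\times_\Bun S$ is a smooth closed subvariety of $T^*S$ of dimension $\dim S$.

Call a $\cD$-module on a smooth variety $Y$ \emph{split along} a smooth closed subvariety $P\subset T^*Y$ if it is a vector bundle of rank $p^{\dim Y}$ on $P^{(1)}$. Such a module splits the Azumaya algebra over $P^{(1)}$. So its sheaf of endomorphisms is $\cO_{P^{(1)}}$, and any two such modules differ by a line bundle on $P^{(1)}$. For example, $\sigma_k$ is split along $C$: by Cayley--Hamilton it is a torsion-free sheaf on $C^{(1)}$, necessarily of rank $p$.

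A $\cD$-module on an open substack of $\Bun_k$ is a compatible system of $\cD$-modules on its charts. We call it split along $J$ if it is split along $J_S$ on each chart $S$.

We need one fact about the eigensheaf of \cite[\S\S4--5]{BB}: the module $\mathcal B_{\sigma_k}$ is split along $J$ and satisfies $H(\mathcal B_{\sigma_k})\simeq\mathcal B_{\sigma_k}\boxtimes\sigma_k$. The next proposition shows that these properties characterize it.

Let $\cU^d\subset\Bun^d_k$ and $\cU^{d+1}\subset\Bun^{d+1}_k$ be open substacks containing the images of $J^d$ and $J^{d+1}$. Assume that $\cU^{d+1}$ contains every $E$ that occurs in the Hecke correspondence over $\cU^d$.

\begin{prop}\label{p:unique}
For $j=d,d+1$, let $M^j$ and $N^j$ be $\cD$-modules on $\cU^j$ that are split along $J$. Suppose that
\[
H(M^{d+1})\simeq M^d\boxtimes\sigma_k,\qquad H(N^{d+1})\simeq N^d\boxtimes\sigma_k .
\]
Then $M^d\simeq N^d$.
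\end{prop}

\begin{proof}
All line bundles below live on Frobenius twists, which we drop from the notation. We have $N^j=M^j\otimes\cL^j$, where $\cL^j=\mathcal Hom_\cD(M^j,N^j)$ descends from the charts to a line bundle on $J^j$. Let
\[
m:J^d\times C\to J^{d+1},\qquad (L,c)\mapsto L(c).
\]
We claim that
\begin{equation}\label{eq:m}
m^*\cL^{d+1}\simeq\cL^d\boxtimes\cO_C .
\end{equation}

Take a chart $S$ of $\cU^d$, and let $q:Z\to S\times X$ be the Hecke correspondence over it. By Lemma~\ref{l:covector}, a point of $\Gamma=(dq)^{-1}(J_Z)$ consists of a point $(E',\phi')$ of $J_S$, a point $x$, and an eigenline of $\phi'(x)$ together with its eigenvalue. Since $C$ is smooth, each eigenvalue has a single eigenline. So $\Gamma$ is the image of a section of $q_\natural$ over $J_S\times C$, and its map to $J^{d+1}$ is given by $m$.

In particular $q_\natural$ is finite on $\Gamma$. By \eqref{eq:functors} and the Hecke property, $L(dq)^*M^{d+1}_Z$ is therefore concentrated in one degree. Functions act on it through the endomorphisms of $M^d_S\boxtimes\sigma_k$, which form the reduced ring $\cO_{J_S\times C}$. So it is a module on $\Gamma$ with its reduced structure.

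It follows that twisting $M^{d+1}$ by $\cL^{d+1}$ twists $H(M^{d+1})$ by $m^*\cL^{d+1}$, compatibly with changes of chart. Comparing the two Hecke properties gives \eqref{eq:m}.

Fix $c_0\in C$, and let $\mathcal P$ be the line bundle on $J$ with fiber $L_{c_0}$ at $L$. It has weight one for the scalars, and $m^*\mathcal P\simeq\mathcal P\boxtimes\cO(c_0)$. By \eqref{eq:m}, the bundles $\cL^d$ and $\cL^{d+1}$ have the same weight $w$. Write $\cL^j=\mathcal P^w\otimes\mathcal M^j$, where $\mathcal M^j$ comes from the Picard variety. Then
\[
m^*\mathcal M^{d+1}\simeq\mathcal M^d\boxtimes\cO(-wc_0).
\]

Hence $\mathcal M^{d+1}$ is invariant under translation by differences of points of $C$, so it is algebraically trivial. Its restriction to an Abel--Jacobi copy of $C$ then has degree zero, which forces $w=0$. That restriction is now trivial, and the autoduality of the Jacobian shows that $\mathcal M^{d+1}$ is trivial. Therefore $\mathcal M^d$ and $\cL^d$ are trivial.
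\end{proof}

\subsection{The reduction of the complex eigensheaf}

Let $\sigma$ be an irreducible connection of rank $n$ over $\CC$. Its eigensheaf $\cF_\sigma$ is, up to shift, a holonomic $\cD$-module \cite{FGV,Ga}. By \cite[\S0.4]{GR1}, together with \cite{GR5}, its characteristic cycle is the cycle of the scheme-theoretic fiber $h^{-1}(0)$.

Every $\Bun^d$ has a nonempty open substack of very stable bundles, that is, stable bundles with no nonzero nilpotent Higgs field \cite{La}. Over it, $h$ is a weighted homogeneous map from the cotangent spaces to the Hitchin base. These spaces have equal dimension, and the zero fiber is supported at the origin. So this family of maps is finite and flat, of degree
\[
\delta=\prod_{i=1}^n i^{\dim H^0(X,\omega^i)} .
\]
In particular the zero section has multiplicity $\delta$ in $h^{-1}(0)$, and $\cF_\sigma$ has generic rank $\delta$ on each component.

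\begin{prop}\label{p:split}
Let $\cU\subset\Bun^d$ be a quasi-compact open substack. For almost all reductions, if the spectral curve of $a(\sigma_k)$ is smooth, then $(\cF_\sigma|_\cU)_k$ is split along $J$.
\end{prop}

\begin{proof}
Let $S$ be a chart covering $\cU$, and put $M=(\cF_\sigma)_S$. Since $M$ is holonomic, $\mathcal Ext^i_\cD(M,\cD)=0$ for $i\neq\dim S$. The same holds for almost all reductions $M_k$.

\'Etale locally on $(T^*S_k)^{(1)}$, the algebra $\cD$ is a matrix algebra, and $M_k$ corresponds to a coherent sheaf $\mathcal N$. The vanishing says that $\mathcal N$ is Cohen--Macaulay of dimension $\dim S$. By Theorem~\ref{th:support}, it is supported on $J_S^{(1)}$.

Since $J^d$ is irreducible, the length $l$ of $\mathcal N$ at a generic point of $J_S^{(1)}$ depends neither on that point nor on the chart. We compute it on a chart $S'$ of very stable bundles on which $\cF_\sigma$ is a vector bundle of rank $\delta$. For almost all reductions, $J_{S'}\to S'_k$ is finite and flat of degree $\delta$. Counting the rank over the structure sheaf of $(S'_k)^{(1)}$ in two ways gives
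\[
\delta\,p^{\dim S'}=l\,\delta\,p^{\dim S'} .
\]
Thus $l=1$.

A Cohen--Macaulay sheaf has no embedded components, so $\mathcal N$ is killed by the ideal of $J_S^{(1)}$. It is then a maximal Cohen--Macaulay sheaf of rank one on a smooth variety, hence a line bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:BB}]
We may assume that $\cU\subset\Bun^d$. A Higgs bundle with integral spectral curve has no nonzero proper invariant subbundle. So consecutive Harder--Narasimhan slopes of its underlying bundle differ by at most $2g-2$. This condition defines a quasi-compact open substack of each $\Bun^j$ over $R$.

We may therefore choose quasi-compact open substacks $\cU^d\supset\cU$ and $\cU^{d+1}$ that satisfy the assumptions preceding Proposition~\ref{p:unique} for every reduction with smooth spectral curve. Include in the model the Hecke isomorphism on $\cU^d\times X$.

By Proposition~\ref{p:split}, the reductions of $\cF_\sigma$ on $\cU^d$ and $\cU^{d+1}$ are split along $J$. They satisfy the Hecke property with eigenvalue $\sigma_k$. Proposition~\ref{p:unique} now identifies the reduction on $\cU^d$ with $\mathcal B_{\sigma_k}$.
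\end{proof}

\end{document}
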